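\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
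\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title{Discrete Series, Affine Slices, and Duflo's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A necessary and sufficient condition is given for a discrete series representation of a real, reductive algebraic group to be admissible on restriction to an arbitrary algebraic subgroup. The condition, conjectured by Duflo, is weak properness of the moment map on the coadjoint orbit. When it holds, the constituents are attached to orbits in the image of the moment map, and they are counted by indices of Dirac operators on the reduced spaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be the identity component of a real, reductive algebraic group, and suppose that $G$ has a compact Cartan subgroup $T$. Let $\pi$ be a discrete series representation of $G$, and let $\cO_\pi\subset\fg^*$ be the coadjoint orbit through its Harish-Chandra parameter. Let $H\subset G$ be an \emph{algebraic subgroup}, meaning an open subgroup of the real points of a Zariski closed subgroup. Restriction of linear forms gives the moment map
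$$q:\cO_\pi\longrightarrow\fh^*.$$
A unitary representation is \emph{admissible} if it is a direct sum of irreducibles with finite multiplicities. A form $f\in\fh^*$ is \emph{strongly regular} if its stabilizer $\fh(f)$ has the least possible dimension and, subject to this, contains a torus of the greatest possible dimension. Such forms make up a non-empty Zariski open set. The map $q$ is \emph{weakly proper} if every compact set of strongly regular forms in $q(\cO_\pi)$ has compact preimage.

\begin{theorem}\label{main}
The following are equivalent.

\noindent (a) The restriction $\pi|_H$ is admissible.

\noindent (b) The map $q$ is weakly proper.

\noindent (c) The fiber $q^{-1}(f)$ is compact for every strongly regular $f$.
\end{theorem}

The equivalence of (a) and (b) is the first part of a conjecture of Duflo; see \cite{LOY} for its statement. The proof also gives the following.

\begin{corollary}\label{chamber}
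Whether $\pi|_H$ is admissible depends only on the Weyl chamber containing the Harish-Chandra parameter of $\pi$.
\end{corollary}

For reductive $H$, admissibility is understood through the work of Kobayashi \cite{Ko} and Duflo and Vargas \cite{DV}, and Paradan \cite{P} computed the multiplicities. In that case the moment map of an admissible restriction is proper. This can fail when $H$ has a unipotent radical, and the cases of the conjecture known to us concern particular families of groups. They include the Borel and Iwasawa subgroups of $\mathrm{SU}(2,1)$, treated by Liu \cite{Li}, and the parabolic subgroups of $\mathrm{Spin}(N,1)$, treated by Liu, Oshima, and Yu \cite{LOY}.

The rest of the conjecture asks that the constituents of $\pi|_H$ and their multiplicities be read off from $q$. Duflo \cite{D} attaches each square integrable irreducible representation $\sigma$ of $H$ to a strongly regular orbit $H\cdot f$ with compact stabilizer $H(f)$, together with a representation of a double cover of $H(f)$. Write $d(\sigma)$ for the dimension of the latter representation. Section 2 recalls these notions in the form we use. If $H(f)$ is connected, then at most one $\sigma$ is attached to $H\cdot f$, and $d(\sigma)=1$. Let $m(\sigma)$ be the multiplicity of $\sigma$ in $\pi|_H$.

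\begin{theorem}\label{mult}
Suppose $\pi|_H$ is admissible. Then every irreducible constituent is attached to a strongly regular orbit contained in $q(\cO_\pi)$. For every orbit $H\cdot f$ to which a square integrable representation is attached,
$$\sum_{\sigma\ \mathrm{attached\ to}\ H\cdot f}d(\sigma)\,m(\sigma)=\big|Q\big(q^{-1}(f)/H(f)_0\big)\big|.$$
\end{theorem}

Here $Q$ is the $\mathrm{Spin}^c$ index of the reduced space, in the sense of Paradan and Vergne \cite{PV}. It is described in section 6. For an open orbit the index is a symplectic volume, and no admissibility hypothesis is needed.

\begin{corollary}\label{volume}
Suppose $H\cdot f$ is open in $\fh^*$. The sum $\sum d(\sigma)m(\sigma)$, taken over the representations attached to $H\cdot f$, is finite if and only if $q^{-1}(f)$ is compact. In that case it equals $\vol(q^{-1}(f))$.
\end{corollary}

Our starting point is Harris's paper \cite{H}. There the wave front cycle of a tempered representation is computed from the precompact intersections of $\cO_\pi$ with Slodowy slices, and this compactness is shown to force the reductive centralizer to be compact modulo the center. We replace Slodowy slices by affine slices determined by $H$, and we show that the intersections of $\cO_\pi$ with these slices control $\pi|_H$. Example \ref{slodowy} compares the two settings.

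The arguments of \cite{H} use a contraction of the slice onto a nilpotent element, which we do not have. Instead we move the parameter of $\pi$ within its chamber. Sections 3 and 4 show that this changes neither the geometric condition nor admissibility. Sections 5 and 6 then work at large parameters, where elementary estimates apply. A linear recurrence carries the multiplicity formula back to every parameter.

Two things are left open. Duflo's conjecture also allows a non-reductive ambient group $G$, which we do not treat. When $H(f)$ is disconnected, Theorem \ref{mult} gives the weighted sum and does not separate its terms.

\section{The Reduction of Mackey and Duflo}

The construction in this section is a form of Duflo's \cite{D}; see also \cite{DKT}. We use only abelian steps, because section 4 requires them.

Regard $G$ as a group of matrices. Fix a maximal compact subgroup $K\supset T$, write $\fg=\fk\oplus\fp$, and give $\fg$ the inner product defined by an invariant form and the Cartan involution. We view $\ft^*$ as a subspace of $\fg^*$. Fix a connected component $C$ of the regular set in $\ft^*$. For $\lambda\in C$, put $\cO_\lambda=G\cdot\lambda$. If $\lambda$ is a Harish-Chandra parameter, write $\pi_\lambda$ for the discrete series. In that case $t\lambda$ is also a Harish-Chandra parameter for every odd $t>0$.

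A \emph{stage} is a triple $(H_k,Z_k,\psi_k)$, where $H_k\subset H$ is algebraic, $Z_k$ is a normal unipotent subgroup of $H_k$, and $\psi_k\in\fz_k^*$ is fixed by $H_k$. The first stage is $(H,1,0)$. Given a stage, let $\fn$ be the Lie algebra of the unipotent radical of $H_k$, taken modulo $\ker\psi_k$. There are three cases.

If the center of $\fn$ is larger than $\fz_k/\ker\psi_k$, let $\fz_{k+1}$ be the preimage of that center. If it is not larger and $\fn$ has nilpotency class $l\ge3$, let $\fz_{k+1}$ be the preimage of the $(l-1)$st term of the lower central series. In the remaining case $\fn$ is zero, a line, or a Heisenberg algebra, with center $\fz_k/\ker\psi_k$, and we call the stage \emph{terminal}.

In the first two cases $\fz_{k+1}\supsetneq\fz_k$, and $\fz_{k+1}/\ker\psi_k$ is abelian. The group $H_k$ acts on the affine space $\mathbb{A}_k$ of extensions of $\psi_k$ to $\fz_{k+1}$. If it has no open orbit, we call the stage \emph{dead}. Otherwise there are finitely many open orbits, and their union has full measure. In each of them choose a point $\psi_{k+1}$, and let $H_{k+1}$ be its stabilizer. This produces a finite tree of stages.

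Let $(H_n,Z,\psi)$ be a terminal stage. Write $H_n=R\ltimes U$ with $R$ reductive and $U$ unipotent, and choose $R$-stable decompositions
$$\fu=\fz\oplus\fv,\qquad \fh=\fr\oplus\fu\oplus\fc,$$
where $\fc$ is a sum of complements to $\fh_{k+1}$ in $\fh_k$. The form $\psi([\cdot,\cdot])$ on $\fv$ is symplectic. Extend $\psi$ by zero on $\fr\oplus\fv\oplus\fc$ to a form $f_0\in\fh^*$, and define
$$S=\{\xi\in\fg^*:\ \xi=f_0\text{ on }\fu\oplus\fc\},\qquad M_\lambda=\cO_\lambda\cap S,\qquad \mu(\xi)=\xi|_{\fr}.$$
Let $J$ be a maximal compact subgroup of $R_0$. Write $\fr=\fj\oplus\fs$ for a Cartan decomposition and $\mu=\mu_\fj+\mu_\fs$. Put $B=JU$. We tacitly replace $J$ by a finite connected cover whenever it acts on spinors or through the metaplectic representation.

\begin{lemma}\label{strata}
(a) For each terminal stage, $H\times_R(f_0+\fr^*)\to\fh^*$ is an open embedding. Different terminal stages have disjoint images.

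\noindent (b) If there is a terminal stage, then there is no dead stage, and the strongly regular forms are the conjugates of the forms $f_0+\nu$ with $\nu\in\fr^*$ regular semisimple.

\noindent (c) If there is no terminal stage, then $H(f)$ is noncompact for every $f\in\fh^*$.
\end{lemma}

\begin{proof}
The orbit of $y\in\mathbb{A}_k$ is open if and only if no $X\in\fz_{k+1}\setminus\fz_k$ satisfies $y([X,\fh_k])=0$. Thus $\psi_{k+1}([\cdot,\cdot])$ is a perfect pairing between $\fz_{k+1}/\fz_k$ and $\fh_k/\fh_{k+1}$. Given a form on $\fh_{k+1}$ extending $\psi_{k+1}$, the group $Z_{k+1}/Z_k$ therefore acts simply transitively, by translations, on its extensions to $\fh_k$. By induction, $Z_k$ acts simply transitively on the extensions to $\fh$ of a form on $\fh_k$ extending $\psi_k$. At a terminal stage, $U/Z$ also acts simply transitively on the extensions of $\psi$ to $\fu$. This proves (a).

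A form outside the images in (a) is conjugate to a form $f$ whose restriction to some $\fz_{k+1}$ lies in a non-open orbit in $\mathbb{A}_k$. Choose $X$ as above. Then $\exp X$ fixes $f|_{\fh_k}$, so an element of $(\exp X)Z_k$ fixes $f$. This element is unipotent and non-trivial, which gives (c).

If there is a terminal stage, then $\fh(f)$ is a torus on a non-empty open set, because $H(f_0+\nu)=R(\nu)$. So the strongly regular forms have toral stabilizers, and they lie in the images in (a). These images are then dense, whereas a dead stage would give an open set missing them. Part (b) follows.
\end{proof}

The proof identifies $M_\lambda$ with $\{\xi\in\cO_\lambda:\xi|_\fu=f_0|_\fu\}/Z$. The group $G$ acts properly on $\cO_\lambda$, so $U$ acts freely. Hence $M_\lambda$ is a symplectic manifold on which $R$ acts properly, with moment map $\mu$. Note that
\begin{equation}\label{fiber}
q^{-1}(f_0+\nu)=\mu^{-1}(\nu).
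\end{equation}

Let $\omega$ be the irreducible unitary representation of $U$ on which $Z$ acts by $e^{i\psi}$. Extend it to the metaplectic double cover $\widetilde R$ of $R$. Let $L^2(G/Z,\psi)$ be the space of functions with $\phi(gz)=e^{i\psi}(z)\phi(g)$ that are square integrable on $G/Z$. The group $G$ acts by left translation, and $H_n$ acts by normalized right translation. As a representation of $G$ this space is tempered, since $Z$ is amenable.

\begin{lemma}\label{mackey}
If there is no terminal stage, then $\pi_\lambda|_H$ is not admissible. Otherwise
$$\pi_\lambda|_H\cong\bigoplus_{\mathrm{terminal\ stages}}\Ind_{H_n}^H(W_\lambda\otimes\omega),$$
where $W_\lambda$ is the unitary representation of $\widetilde R$ for which $\overline\pi_\lambda\otimes W_\lambda\otimes\omega$ is the $\overline\pi_\lambda$-isotypic part of $L^2(G/Z,\psi)$. The restriction is admissible if and only if every $W_\lambda|_J$ is admissible.
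\end{lemma}

\begin{proof}
Fourier transform along $Z_{k+1}/Z_k$ gives
$$L^2(G/Z_k,\psi_k)=\int_{\mathbb{A}_k}^\oplus L^2(G/Z_{k+1},y)\,dy.$$
By the imprimitivity theorem, the part over the orbit of $\psi_{k+1}$ is induced from the representation of $H_{k+1}$ on $L^2(G/Z_{k+1},\psi_{k+1})$. This induction preserves spaces of intertwining operators, and different orbits give disjoint representations. All of this commutes with the left action of $G$. Starting from the isotypic part $\overline\pi_\lambda\otimes\pi_\lambda$ of $L^2(G)$, we obtain the decomposition. At a dead stage there is no irreducible subrepresentation of $H_k$, because its spectral measure would be carried by a single orbit, which is a null set.

It remains to compare admissibility for $\widetilde R$ and for $J$, which is done as in \cite{DV}. Admissibility for a compact subgroup implies admissibility for the group. For the converse, note that $L^2(G/Z,\psi)$ is a multiple of $\Ind_Z^{H_n}e^{i\psi}$, so $W_\lambda$ embeds in a multiple of $L^2(\widetilde R)$. If $W_\lambda$ is admissible, it is therefore a sum of discrete series of $\widetilde R_0$ with finite multiplicities. Each representation of $J$ occurs in only finitely many discrete series.
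\end{proof}

The square integrable representations of $H$ are the representations $\sigma=\Ind_{H_n}^H(\delta\otimes\omega)$, with $\delta$ a genuine discrete series of $\widetilde R$. Let $\delta_\nu$ be the discrete series of $\widetilde R_0$ with Harish-Chandra parameter $\nu\in\fr^*$. If $\delta_\nu$ occurs in $\delta$, then $\sigma$ is \emph{attached} to $H\cdot(f_0+\nu)$, and $d(\sigma)$ is the multiplicity of $\delta_\nu$ in $\delta$. Thus
\begin{equation}\label{weighted}
\sum_{\sigma\ \mathrm{attached\ to}\ H\cdot(f_0+\nu)}d(\sigma)m(\sigma)=[W_\lambda:\delta_\nu].
\end{equation}

\begin{lemma}\label{dilate}
The representation $W_\lambda|_J$ is unchanged when $\psi$ is replaced by $t\psi$, $t>0$.
\end{lemma}

\begin{proof}
We may assume $n\geq1$. Let $N_k\subset H$ be the group of elements that normalize $Z_1,\dots,Z_k$ and multiply $\psi_k$ by a positive scalar. We claim that every positive scalar occurs. Assume this for $N_k$. By construction $N_k$ normalizes $Z_{k+1}$. It acts on $\bigcup_{t>0}t\mathbb{A}_k$, and there the orbit of each $t\psi_{k+1}$ is open. The ray through $\psi_{k+1}$ is connected, so it lies in one orbit. The claim follows by induction.

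Choose a Levi factor of $N_n$ containing $R$. The scaling character is non-trivial on its connected center. So there is an element that centralizes $R_0$, normalizes $U$, and carries $\psi$ to $t\psi$. Right translation by this element gives the isomorphism.
\end{proof}

\section{Three Lemmas on the Moment Map}

Fix a terminal stage. An element of $B$ or $\fb$ has the same eigenvalues as its projection to $J$ or $\fj$. We will use two consequences.

First, for $g\in G$ put
$$\fd_g=\{(\Ad(g)Y,\,Y+\fz):Y\in\fb\}\subset\fg\times(\fb/\fz).$$
These subspaces lie in the closed cone of pairs $(X,y)$ such that $X$ and the $\fj$-component of $y$ have the same eigenvalues. That cone meets $\ft\times0$ only at zero. Therefore:
\begin{enumerate}
\item[(A)] The angle between $\fd_g$ and $\ft\times0$ is bounded below, independently of $g$.
\end{enumerate}
Second, the exponential map is a bijection from the elements of $\fb$ with small $\fj$-component to the elements of $B$ with small $J$-component. The same holds modulo any connected subgroup of $U$ that is normal in $B$. Therefore:
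\begin{enumerate}
\item[(B)] There is a neighborhood of $1$ in $G$ such that, for every $g$, the elements of $gBg^{-1}$ in this neighborhood have their logarithms in $\Ad(g)\fb$.
\end{enumerate}

For a compact set $\Gamma\subset G\cdot C$ and $b>0$, define
$$\cK(\Gamma,b)=\{gZ:\ \text{there is }\eta\in\Gamma\text{ with }(g^{-1}\eta)|_\fz=\psi\text{ and }|(g^{-1}\eta)|_\fb|\le b\}.$$

\begin{lemma}\label{lift}
Let $\lambda\in C$. Then $M_\lambda$ is non-empty if and only if some $\cK(\Gamma,b)$ is non-empty. The map $\mu_\fj:M_\lambda\to\fj^*$ is proper if and only if every $\cK(\Gamma,b)$ is precompact in $G/Z$. In particular, neither condition depends on $\lambda$.
\end{lemma}

\begin{proof}
Taking $\Gamma=\{\lambda\}$ gives one implication in each assertion. For the others, let $p:G\cdot C\to C$ be the smooth map sending an element to its conjugate in $C$. At a point of $C$ its differential is restriction to $\ft$. The affine space
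$$\{(\eta,\kappa)\in\fg^*\times(\fb/\fz)^*:\ (g^{-1}\eta)|_\fb+\kappa=f_0|_\fb\}$$
is parallel to $\fd_g^\perp$. Suppose it contains a point $(\lambda_1,\kappa_1)$ with $\lambda_1$ in a fixed compact subset of $C$. By (A), the differential of $(\eta,\kappa)\mapsto p(\eta)$ on this affine space has a right inverse at that point, with norm bounded independently of $g$. By the inverse function theorem there is $r>0$, independent of $g$, such that every $\lambda_2$ within $r$ of $\lambda_1$ is attained within a fixed small distance of $(\lambda_1,\kappa_1)$.

Now let $gZ\in\cK(\Gamma,b)$. Multiplying $g$ on the left by an element of a fixed compact set, we may assume that $\eta\in C$. Apply the previous paragraph a bounded number of times along the segment from $\eta$ to $\lambda$. Then multiply on the right by a bounded element of $\exp\fv$ and by an element of $Z$. We obtain $g'$ such that $g'^{-1}\lambda\in M_\lambda$. Moreover $\mu_\fj(g'^{-1}\lambda)$ is bounded in terms of $\Gamma$, $b$, and $\lambda$, and $gZ$ is obtained from $g'Z$ by bounded left and right translations. Both assertions follow.
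\end{proof}

\begin{lemma}\label{dense}
The map $q$ takes strongly regular values on a dense open subset of $\cO_\lambda$.
\end{lemma}

\begin{proof}
Since $\cO_\lambda$ is a connected analytic manifold, one such value suffices. Let $\fg_1$ be the largest ideal of $\fg$ contained in $\fh$. Write $\fg=\fg_1\oplus\fg_2$ and $\fh=\fg_1\oplus\fh_2$, with $\fg_2$ an algebraic ideal and $\fh_2\subset\fg_2$. Each $\ft\cap\Ad(g)\fh$ is the Lie algebra of a subtorus of $T$, and there are countably many subtori. If one of these Lie algebras is not contained in $\fg_1$, it lies in $\Ad(g)\fh$ only for $g$ in a proper analytic subset of $G$. Hence there is $\xi\in\cO_\lambda$ with $\fh\cap\fg(\xi)\subset\fg_1$. The projection $\cO_\lambda\to\fh_2^*$ is a submersion at $\xi$, so it takes a strongly regular value. The projection to $\fg_1^*$ is always regular semisimple.
\end{proof}

\begin{lemma}\label{proper}
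The following are equivalent: $\mu_\fj$ is proper; $\mu$ is proper; $\mu^{-1}(\nu)$ is compact for every regular semisimple $\nu\in\fr^*$.
\end{lemma}

\begin{proof}
Each condition implies the next. Assume the last, and assume that $M=M_\lambda$ is non-empty. We show that the sets $\{|\mu_\fj|\le b\}$ have finite volume, and then that they are compact.

Let $M'$ be the preimage of the regular semisimple set. By Lemmas \ref{strata} and \ref{dense}, its complement is a nowhere dense semialgebraic set, hence null. If $\nu\in\mu(M')$, then $R(\nu)$ acts properly on a non-empty compact set, so it is compact. Thus $R_0$ has a compact Cartan subgroup $T_R\subset J$, and $\mu(M')\subset R_0\cdot\ft_R^*$. With norms defined by an invariant form on $\fr$, it follows that $|\mu_\fs|\le|\mu_\fj|$ on $M$.

The cross section $N=M'\cap\mu^{-1}(\ft_R^*)$ is a semialgebraic Hamiltonian $T_R$-manifold whose moment map has compact fibers. Each of its finitely many components is mapped into an affine subspace, submersively on a dense open set. By Hardt's triviality theorem \cite{Ha} and Sard's theorem, this subspace is the union of a set of lower dimension and finitely many connected open sets over which the map is a proper submersion. Over each of these, the image of Liouville measure has polynomial density \cite{DH}. Hence $N\cap\{|\mu|\le b\}$ has finite volume. Now
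$$\vol\{|\mu|\le b\}\le\int_{N}\vol\{\nu\in R_0\cdot\mu(x):|\nu|\le b\}\,dx.$$
The integrand vanishes for $|\mu(x)|>b$, and it is bounded by Harish-Chandra's theorem on orbital integrals \cite{HC}. So the volume is finite.

Suppose that $\xi_l=g_l^{-1}\lambda$ tends to infinity in $M$ with $\mu_\fj(\xi_l)$ bounded. Let $V\subset\fb^*$ be the coadjoint orbit of $w_0=f_0|_\fb$. It is a copy of $\fv$, on which $B/Z$ acts by Euclidean motions. Write $V^-$ for $V$ with the opposite symplectic form. Then $M$ is the symplectic quotient of $\cO_\lambda\times V^-\times T^*J$ by $B$.

Translate the first factor by $g_l$. The point $\xi_l$ is then represented by a point $(\lambda,w_0,\kappa_l)$, with $\kappa_l$ bounded in $T_1^*J$. The group $B$ becomes the subgroup of $G\times(B/Z)$ with Lie algebra $\fd_{g_l}$. The stabilizer of the point in $G\times(B/Z)$ is $T\times1$. By (A), an orthonormal basis of $\fd_{g_l}$ gives uniformly independent tangent vectors there. The corresponding components of the moment map have uniformly independent differentials and bounded higher derivatives. So the zero level contains a slice to the action of fixed small radius, whose symplectic volume is bounded below independently of $l$.

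These slices embed in $M$. Indeed, suppose an element carries one point of a slice to another. Its component in $B/Z$ is close to $1$. Its component in $G$ is close to $T$ and has eigenvalues close to $1$, so it is close to $1$. By (B), the element is the exponential of a small vector in $\fd_{g_l}$. It is therefore trivial, by transversality.

The images of the slices leave every compact subset of $M$, and $\mu_\fj$ is bounded on their union. This contradicts the finiteness of volume.
\end{proof}

\section{Zuckerman's Translation Principle}

In this section, a \emph{smooth representation} is a smooth Fr\'echet representation of moderate growth. The next lemma is an analogue of the exactness of the Bernstein--Zelevinsky functors. Related results appear in \cite{dC} and \cite{AGS}.

\begin{lemma}\label{exact}
Let $E$ be a smooth representation of $H_k$ on which $Z_k$ acts by $e^{i\psi_k}$. Let $E'$ be the quotient of $E$ by the span of the vectors $Yv-i\psi_{k+1}(Y)v$, $Y\in\fz_{k+1}$.

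\noindent (a) The quotient $E'$ is a smooth representation of $H_{k+1}$, and $E\mapsto E'$ is exact.

\noindent (b) Suppose $E$ embeds continuously and densely in a unitary representation $\rho$ whose part over the orbit of $\psi_{k+1}$ is $\Ind_{H_{k+1}}^{H_k}\rho'$. Then a twist of $E'$ by a positive character embeds continuously and densely in $\rho'$.
\end{lemma}

\begin{proof}
Choose a complement $\mathbb{R}^d$ to $\fz_k$ in $\fz_{k+1}$. The operators $a(X)=e^{-i\psi_{k+1}(X)}\exp X$ form a representation of $\mathbb{R}^d$ on $E$ of polynomial growth. Let $ix_1,\dots,ix_d$ be its generators, so that $E'=E/\sum x_lE$. Identify $\mathbb{A}_k$ with the dual of $\mathbb{R}^d$, with origin $\psi_{k+1}$. For $u\in C_c^\infty(\mathbb{A}_k,E)$, put
$$I(u)=(2\pi)^{-d}\int a(X)\Big(\int e^{-i\langle y,X\rangle}u(y)\,dy\Big)dX.$$
The integral converges absolutely, and $I(y_lu)=I(x_lu)=x_lI(u)$.

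The orbit of the origin is open. So, for $y$ near $0$, we may choose $s(y)\in H_k$ smoothly with $s(y)\cdot0=y$ and $s(0)=1$. Fix a smooth function $\alpha$ supported near $0$ with $\alpha(0)=1$, and define
$$Pv=I\big(y\mapsto\alpha(y)s(y)v\big).$$
The operator $s(y)x_ls(y)^{-1}$ is a linear combination of the $x_m-y_m$ with smooth coefficients. Hence $P$ kills $\sum x_lE$. On the other hand, $v-s(y)v=\sum y_lu_l(y)$ with $u_l$ smooth, so $I(\alpha v)-Pv\in\sum x_lE$. Also $I(\alpha v)-v\in\sum x_lE$, because
$$a(X)v-v=i\sum X_lx_l\int_0^1a(rX)v\,dr.$$
Thus $P$ is a continuous projection with kernel $\sum x_lE$. It commutes with all continuous intertwining maps, which proves (a).

For (b), vectors in $E$ give smooth sections of the Hilbert bundle over the open orbit. Evaluation at the origin is a continuous map $e:E\to\rho'$, equivariant up to a modular character. Its image is dense because $E$ is dense and $H_k$-stable. The vector $I(u)$ is the section whose value at $y$ is the value of $u(y)$ at $y$. This is clear when $u$ is a scalar function times a vector, and it follows in general by continuity. So $Pv$ is the section $\alpha(y)s(y)e(v)$, and $\ker e=\ker P$.
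\end{proof}

Fix a terminal stage. Write $[W_\lambda]$ for the formal sum of the $J$-types of $W_\lambda$. For a Harish-Chandra parameter $\lambda$, the weight $2\lambda$ is integral. Define virtual algebraic representations $F_0,\dots,F_N$ of $G$ by
\begin{equation}\label{poly}
\prod_w(x-e^{2iw\lambda})=\sum_{l=0}^NF_l\,x^l,
\end{equation}
where $w$ runs over the complex Weyl group. Note that $F_0$ is a unit.

\begin{corollary}\label{translate}
Whether $W_\lambda$ is zero, and whether $W_\lambda|_J$ is admissible, do not depend on the Harish-Chandra parameter $\lambda\in C$. In the admissible case, for every odd $t>0$,
$$\sum_{l=0}^N F_l|_J\cdot[W_{(t+2l)\lambda}]=0.$$
\end{corollary}

\begin{proof}
Given a smooth representation $E$ of $H$, apply Lemma \ref{exact} along the branch leading to the terminal stage. Choose a $J$-invariant positive complex structure on $\fv$. The matrix coefficient of the vacuum vector of $\omega$ is a Gaussian on $\fv$, and integration against its conjugate is, after normalization, an idempotent commuting with $J$. Take the image of this idempotent, and twist by the inverse of the character of $J$ on the vacuum. Let $[E]$ be the formal sum of the $J$-types of the result, with infinite multiplicities allowed.

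By Lemma \ref{exact}, $[E]$ is additive in short exact sequences, and $[\pi_\lambda^\infty]=[W_\lambda]$. Let $F$ be an algebraic representation of $H$. At each stage, $F$ has an $H_k$-stable filtration on whose quotients the unipotent radical of $H_k$ acts trivially. Exactness therefore gives $[E\otimes F]=F|_J\cdot[E]$.

The Casselman--Wallach globalization is exact \cite[Chapter 11]{Wa}. The discrete series with parameters in $C$ belong to one coherent family, and each is a subquotient of the tensor product of any other with a finite dimensional representation \cite{Z}. The second fact gives the first assertion. The first fact shows that $\sum F_l\otimes\pi_{(t+2l)\lambda}$ is zero in the Grothendieck group, since $e^{2i\lambda}$ is a root of \eqref{poly}. This gives the recurrence.
\end{proof}

\section{Proof of Theorem 1.1}

Let $\{X_a\}$ be an orthonormal basis of $\fg$. For a smooth vector $v$ in a unitary representation of $G$, put
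$$\Delta_\lambda(v)=\sum_a\|X_av-i\lambda(X_a)v\|^2.$$
Use the positive roots defined by $C$, and let $\rho_c$ be the half sum of the compact ones. In an irreducible representation, $\Delta_\lambda$ is diagonalized by weight vectors in $K$-types. On a unit vector of weight $\beta$ in a $K$-type of highest weight $\gamma$, its value is
\begin{equation}\label{energy}
\sum_{X_a\in\fp}\|X_av\|^2+\big(|\gamma|^2+2\langle\gamma,\rho_c\rangle-|\beta|^2\big)+|\beta-\lambda|^2.
\end{equation}
The first term is the difference of the Casimir eigenvalues for $K$ and $G$. We use the standard facts on discrete series and tempered representations in \cite{Kn}. The lowest $K$-type of $\pi_\lambda$ has highest weight $\lambda+O(1)$. Hence its unit highest weight vector $v_\lambda$ satisfies
\begin{equation}\label{coherent}
\Delta_\lambda(v_\lambda)=O(1+|\lambda|).
\end{equation}

\begin{lemma}\label{spectral}
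Let $\lambda\in C$. There is $\epsilon>0$ with the following property for all large $t$. An irreducible tempered representation containing a unit vector with $\Delta_{t\lambda}(v)\le\epsilon^2t^2$ is a discrete series $\pi_{\lambda'}$ with $\lambda'\in C$ and $|\lambda'|\le2t|\lambda|$.
\end{lemma}

\begin{proof}
We may take $v$ as in \eqref{energy}. Since $\langle\gamma,\lambda\rangle\ge\langle\beta,\lambda\rangle$, we have $|\gamma-t\lambda|\le\epsilon t$. The vector $v$ is an eigenvector of $\sum X_a^2$ with eigenvalue $O(t^2)$. Hence $\|uv\|=O(t^d)$ for $u\in U(\fg)$ of degree $d$. In $\langle uv,v\rangle$, we may therefore replace the factors $X_a$ of $u$ by $it\lambda(X_a)$ one at a time, with total error $O(\epsilon t^d)$. Apply this to generators of the center of $U(\fg)$. For small $\epsilon$ and large $t$, the infinitesimal character divided by $t$ is as close as we like to the Weyl group orbit of $\lambda$.

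The infinitesimal character of a tempered representation outside the discrete series has singular real part, since a noncompact Cartan subgroup of $G$ has a real root. So our representation is a discrete series. Let $\lambda'$ be its $K$-dominant parameter. Then $|\lambda'|/t$ is close to $|\lambda|$. The weight $\gamma$ differs from the highest weight of the lowest $K$-type by a sum of roots positive on $\lambda'$, so $\langle\gamma,\lambda'\rangle\ge|\lambda'|^2-O(t)$. It follows that $\lambda'/t$ is close to $\lambda$.
\end{proof}

\begin{proposition}\label{key}
For each terminal stage, $W_\lambda|_J$ is admissible if and only if $\mu_\fj:M_\lambda\to\fj^*$ is proper. If $M_\lambda$ is empty, then $W_\lambda=0$.
\end{proposition}

\begin{proof}
Write $L_X\phi(g)$ and $R_X\phi(g)$ for the derivatives at $r=0$ of $\phi(\exp(rX)g)$ and $\phi(g\exp rX)$. For $\phi\in L^2(G/Z,\psi)$, put
$$\Delta^L_{t\lambda}(\phi)=\sum_a\|L_{X_a}\phi-it\lambda(X_a)\phi\|^2,\qquad\Delta^R(\phi)=\sum_Y\|R_Y\phi\|^2,$$
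where $Y$ runs over orthonormal bases of $\fj$, $\fv$, and $\fz$. On a constituent $\overline{\pi'}$ of the left action, $\Delta^L_{t\lambda}$ is the form $\Delta_{t\lambda}$ of $\pi'$.

Suppose $\mu_\fj$ is proper. By Corollary \ref{translate}, we may replace $\lambda$ by $t\lambda$ with $t$ odd and large. Fix a $J$-type $\tau$. Let $E\subset L^2(G/Z,\psi)$ be the tensor product of $\overline v_{t\lambda}$, the $\tau$-isotypic part of $W_{t\lambda}$, and the vacuum vector. By \eqref{coherent}, unit vectors $\phi\in E$ satisfy $\Delta^L_{t\lambda}(\phi)\le c_1t$ and $\Delta^R(\phi)\le c_2$, with $c_1$ independent of $t$ and $\tau$.

Where $\phi(g)\ne0$, define $\eta_g\in\fg^*$ by $\eta_g(X)=\operatorname{Im}(L_X\phi(g)/\phi(g))$. Then $(g^{-1}\eta_g)(Y)=\operatorname{Im}(R_Y\phi(g)/\phi(g))$. In particular $(g^{-1}\eta_g)|_\fz=\psi$, and
$$\int_{G/Z}|\eta_g-t\lambda|^2|\phi|^2\le c_1t,\qquad\int_{G/Z}|(g^{-1}\eta_g)|_\fb|^2|\phi|^2\le c_2.$$
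Let $\Gamma$ be the closed ball of radius $2\sqrt{c_1t}$ about $t\lambda$. It lies in the open cone $G\cdot C$ when $t$ is large. By Chebyshev's inequality, at least half of the mass of $\phi$ lies in $\cK(\Gamma,2\sqrt{c_2})$. This set is precompact by Lemma \ref{lift}. An infinite orthonormal sequence in $E$ would tend to zero in $L^2$ on it, by Rellich's lemma. So $E$ is finite dimensional. If $M_\lambda$ is empty, then so is this set, and $E=0$.

Now suppose $\mu_\fj$ is not proper. We construct wave packets that escape to infinity; compare the test vectors in \cite{HW} and \cite{NV}. Fix a large $t$. By Lemma \ref{lift}, there are $g_l\to\infty$ in $G/Z$ such that $\xi_l=g_l^{-1}(t\lambda)$ lies in $M_{t\lambda}$ and $|\xi_l|_\fb|\le b$, with $b$ independent of $l$. Put $r=t^{-2/3}$, and choose $r'>0$ with $r'$ and $br'^2$ small. Let $\alpha\ge0$ be a smooth function on $\mathbb{R}$, supported in $[-1,1]$ and equal to $1$ near $0$. Define functions supported near the identity in $G$ and $B$ by
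$$u(\exp X)=\alpha(|X|/r)e^{it\lambda(X)},\qquad u'_l(\exp Y)=\alpha(|Y|/r')e^{i\xi_l(Y)}.$$
Set
$$\phi_l(g)=\int_B\int_Zu(gz^{-1}y^{-1}g_l^{-1})\,u'_l(y)\,e^{i\psi}(z)\,dz\,dy.$$

There is almost no cancellation in this integral. Suppose $\exp(X)g_l\exp(Y)z=\exp(X')g_l\exp(Y')z'$, with $|X|,|X'|\le r$ and $|Y|,|Y'|\le r'$. By (B),
$$\log\big(\exp(-X')\exp X\big)=\Ad(g_l)Y'',$$
where $Y''\in\fb$ has small $\fj$-component and $\exp Y''=\exp(Y')z'z^{-1}\exp(-Y)$. Evaluate $t\lambda$ on both sides. We may compute $\xi_l(Y'')$ modulo $\ker\psi$, where $\fz$ is central. This gives
$$t\lambda(X-X')=\xi_l(Y'-Y)+\psi(\log z')-\psi(\log z)+O(tr^2+br'^2).$$
So for each $g$ the phase of the integrand is nearly constant. Hence $|\phi_l|\ge\frac12\phi_l^+$, where $\phi_l^+$ is the integral of the absolute value of the integrand.

The operators $L_X$ and $R_Y$ act on $\phi_l$ by differentiating $u$ and $u'_l$. For unit $X$, the function $L_Xu-it\lambda(X)u$ is $O(tr+r^{-1})=O(t^{2/3})$. The characteristic function of the support of $u$ is dominated by a sum of a bounded number of left translates of $|u|$. The same holds for $u_l'$, with right translates. These translations do not change $\|\phi_l^+\|$. After normalizing so that $\|\phi_l\|=1$, we obtain
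$$\Delta^L_{t\lambda}(\phi_l)\le c_3t^{4/3},\qquad\sup_l\Delta^R(\phi_l)<\infty,$$
with $c_3$ independent of $t$ and $l$.

By Lemma \ref{spectral}, if $t$ was chosen large enough, at least half of the mass of each $\phi_l$ lies in a fixed finite sum of the spaces $\overline\pi_{\lambda'}\otimes W_{\lambda'}\otimes\omega$ with $\lambda'\in C$. Suppose $W_\lambda|_J$ were admissible. Then every $W_{\lambda'}|_J$ would be, by Corollary \ref{translate}. The Casimir operator of $K$, the harmonic oscillator on $\omega$, and the Casimir operator of $J$ commute, and their sum would have compact resolvent on this finite sum of spaces. The projections of the $\phi_l$ would thus form a precompact set. But $\phi_l\to0$ weakly, since the supports leave every compact set. So the projections would tend to zero in norm, a contradiction.
\end{proof}

We can now prove Theorem \ref{main}. If there is no terminal stage, then (a) fails by Lemma \ref{mackey}. By Lemma \ref{dense}, some strongly regular $f$ has a non-empty fiber. The noncompact group $H(f)$ acts properly on it, so (b) and (c) fail as well.

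Suppose there are terminal stages. By Lemma \ref{mackey} and Proposition \ref{key}, (a) holds if and only if $\mu_\fj$ is proper at every terminal stage. By Lemmas \ref{strata} and \ref{proper} and by \eqref{fiber}, this is equivalent to (c), and also to properness of every $\mu$. Properness of $\mu$ implies that $q$ is proper over the open set $H\times_R(f_0+\fr^*)$. These open sets cover the strongly regular forms, so (c) implies (b). Finally, (b) implies (c) by definition. This proves Theorem \ref{main}. Corollary \ref{chamber} follows from Lemma \ref{mackey} and Corollary \ref{translate}.

\section{Proof of Theorem 1.3}

Fix a Harish-Chandra parameter $\lambda\in C$ and a terminal stage for which $M=M_\lambda$ is non-empty and $\mu_\fj$ is proper. For $\nu\in\mu(M)$, the group $R(\nu)$ acts properly on a compact fiber, so it is compact. In particular $R_0$ has a compact Cartan subgroup $T_R\subset J$.

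As in \cite{We} and \cite{P}, put $Y=\mu^{-1}(\fj^*)$. If $\nu\in\mu(Y)$, then $\fr(\nu)$ is stable under the Cartan involution, hence contained in $\fj$. So $X\mapsto\operatorname{ad}^*(X)\nu$ maps $\fs$ isomorphically onto $\fs^*$. Thus $\mu_\fs$ vanishes transversally on $Y$, and $Y$ is a Hamiltonian $J$-manifold with proper moment map $\mu$. Its stabilizers lie in conjugates of $T$, so they are abelian. Since $Y$ is semialgebraic, $|\mu|^2$ has finitely many critical values.

Let $\Sigma_\fs$ be the graded spin module of $\fs$. For odd $t>0$, put
$$E_t=[W_{t\lambda}]\cdot(\Sigma_\fs^+-\Sigma_\fs^-).$$
We will identify $E_t$ with an index on $Y$. For a $J$-type $\tau$, let $|\tau|$ be the norm of its highest weight. Fix $c>0$. Until \eqref{larget}, we consider only $J$-types with $|\tau|\le ct$.

\smallskip
First, we realize $W_{t\lambda}$ as the kernel of an operator. Give $\fv$ a $J$-invariant inner product compatible with its symplectic form. Let $\Sigma$ be the graded spin module of $(\fg/\ft)\oplus\fv$, and write $\mathbf{c}$ for Clifford multiplication. Consider the square integrable functions $\phi:G\to\Sigma$ that transform by $e^{it\lambda}\otimes\Sigma$ under $T$ on the left and by $e^{it\psi}$ under $Z$ on the right. They are sections of a vector bundle on $\mathcal{X}=T\backslash G/Z$. Define
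$$D_t=\sum_{X}\mathbf{c}(X)L_X+\sum_{X'}\mathbf{c}(X')R_{X'}+A,$$
where $X$ and $X'$ run over orthonormal bases of $\ft^\perp$ and $\fv$. The constant endomorphism $A$ is independent of $t$. It is chosen so that $D_t$ is the sum of three operators: Parthasarathy's operator for $\fp$; Kostant's cubic operator for $\fk/\ft$, formed with the diagonal action of $\fk$ on functions and spinors for $\fp$; and the second sum above. These anticommute, so the kernel of $D_t$ is the intersection of their kernels.

The third operator acts on the tensor product of the oscillator representation with the spinors for $\fv$. Its kernel is the line spanned by the vacuum and an extreme spinor, and $J$ acts trivially on this line. The kernel of the second replaces the $T$-invariants by the $K$-invariants with coefficients in the representation of highest weight $t\lambda-\rho_c$ \cite{Kos}. A representation contributing to the kernel of the first has the infinitesimal character of $\overline\pi_{t\lambda}$ \cite{HP}. Being tempered, it is a discrete series. By \cite{AS} it is $\overline\pi_{t\lambda}$, and it contributes one line, in a degree depending only on $C$. With Lemma \ref{dilate}, this shows that $\ker D_t\cong W_{t\lambda}$ as a representation of $J$, in a single degree independent of $t$.

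\smallskip
Next, we estimate $D_t$ at infinity. Put $|\nabla\phi|^2=\sum|L_X\phi|^2+\sum|R_{X'}\phi|^2$. The commutators in $D_t^2$ are first order operators in the $L_X$, plus terms from $\ft$ and $\fz$ of size $O(t)$. Hence
$$\|D_t\phi\|^2\ge\tfrac14\|\nabla\phi\|^2-O(t)\|\phi\|^2.$$
Write $|R_\fj\phi|$ for the norm of the right derivative along $\fj$. If $\phi$ is $\tau$-isotypic and $t$ is large, then $\|R_\fj\phi\|\le(c+1)t\|\phi\|$.

Choose $\epsilon$ so that the closed ball $\Gamma$ of radius $2\epsilon$ about $\lambda$ lies in $G\cdot C$. Suppose that at a point $g$ we have $\phi\neq0$, $|\nabla\phi|\le\epsilon t|\phi|$, and $|R_\fj\phi|\le2(c+1)t|\phi|$. Define $\eta(X)=\operatorname{Im}\langle L_X\phi,\phi\rangle/(t|\phi|^2)$. Then $\eta\in\Gamma$, and as in Proposition \ref{key} we get $gZ\in\cK(\Gamma,b)$ with $b$ independent of $t$. By Lemma \ref{lift}, outside a compact set independent of $t$ we therefore have
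$$t^2|\phi|^2\le\epsilon^{-2}|\nabla\phi|^2+\tfrac14(c+1)^{-2}|R_\fj\phi|^2.$$
Integrating, we find $c'>0$ such that
\begin{equation}\label{gap}
\|D_t\phi\|\ge c't\|\phi\|
\end{equation}
for large $t$ and all $\tau$-isotypic $\phi$ compactly supported outside that set. Call a $J$-stable region \emph{coercive} if such an estimate holds there.

\smallskip
We now describe $D_t$ geometrically. With $V$ and $w_0$ as in Lemma \ref{proper}, we have $\mathcal{X}=(\cO_\lambda\times V^-)/U$, and the quotient metric is complete. Our sections are the restrictions to $\cO_\lambda\times\{w_0\}$ of the $U$-invariant spinors on $\cO_\lambda\times V^-$, twisted by a connection whose curvature is $t$ times the symplectic form. Up to a term independent of $t$, $D_t$ is the Dirac operator of this product.

Let $\Phi(\xi,w)=(\xi-w)|_\fu$ be the moment map for $U$. It vanishes transversally, and its zero set in $\mathcal{X}$ is $M$. By Kostant's formula, the covariant derivative of an invariant section along an orbit of $U$ is multiplication by $-it\Phi$, plus a term independent of $t$. Separating horizontal and vertical directions gives
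\begin{equation}\label{system}
D_t=\mathcal{D}_t+t\Psi+A'.
\end{equation}
Here $\mathcal{D}_t$ is the Dirac operator on $\mathcal{E}\otimes\cL^{(t-1)/2}$, where $\mathcal{E}$ is our bundle for $t=1$ and $\cL$ is the line bundle defined by $(2\lambda,2\psi)$. The odd self-adjoint endomorphism $\Psi$ is $\pm i$ times Clifford multiplication by $\Phi$, regarded as a vertical covector. It anticommutes with Clifford multiplication by $T\mathcal{X}$, and its square is a scalar. The endomorphism $A'$ is independent of $t$. The $J$-moment map of the connection on $\cL$ is $2m$, where $m=\mu_\fj$ on $M$.

The next lemma applies to any $J$-invariant family of the form \eqref{system}, with $\Psi$ having the algebraic properties just stated. Call $\{\Psi=0,\ |m|\le c\}$ its \emph{well}. The proof is the usual relative index argument \cite{Bu}.

\begin{lemma}\label{local}
Suppose the manifold is complete, the well is compact, and the complement of a compact set is coercive. For large $t$ and $|\tau|\le ct$, the $\tau$-isotypic part of $D_t$ is Fredholm. Its index depends only on the restriction of the family to a neighborhood of the well. It is unchanged by a deformation on that neighborhood during which the wells stay in a fixed compact subset. The lower bound on $t$ is independent of $\tau$.
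\end{lemma}

\begin{proof}
The Fredholm property follows from ellipticity and \eqref{gap}. On a compact set, the Lichnerowicz formula gives
$$\|D_t\phi\|^2\ge\tfrac12\|\nabla\phi\|^2+\tfrac12t^2\|\Psi\phi\|^2-O(t)\|\phi\|^2,$$
where $\nabla$ now denotes the connection. Let $\mathsf{L}\phi$ be the Lie derivative along $\fj$, so that $\|\mathsf{L}\phi\|\le(ct+O(1))\|\phi\|$. On a compact set missing the well, Kostant's formula gives $\epsilon,c_4>0$ with
$$(c+\epsilon)t|\phi|\le|\mathsf{L}\phi|+c_4\big(|\nabla\phi|+t|\Psi\phi|+|\phi|\big).$$
Such a set is therefore coercive. The same holds for a cylinder with compact cross section and product data that misses the well. These estimates patch together under invariant cutoff functions with bounded derivatives, since the errors are $O(1)\|\phi\|$.

Choose a compact invariant neighborhood $\mathcal{X}_0$ of the well with smooth boundary, and deform the data to product form in a thin collar of the boundary. Cut along the boundary and attach half cylinders to both pieces. Denote the results by $\widehat{\mathcal{X}}_0$ and $\widehat{\mathcal{X}}_1$. A rotation through a right angle across the collar identifies the $L^2$ sections on the disjoint union of the original manifold and $\mathbb{R}\times\partial\mathcal{X}_0$ with those on $\widehat{\mathcal{X}}_0\sqcup\widehat{\mathcal{X}}_1$. It intertwines the operators up to a compactly supported endomorphism, so the indices agree. The full cylinder and $\widehat{\mathcal{X}}_1$ are coercive, so they contribute zero. Thus the index is that of $\widehat{\mathcal{X}}_0$. A deformation as in the statement gives a continuous family of Fredholm operators on a suitable $\widehat{\mathcal{X}}_0$.
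\end{proof}

Tensor $D_t$ with $\Sigma_\fs$, so that its index becomes $\pm E_t$. Extend $\mu_\fs$ equivariantly from $M$ to a neighborhood of the well, and deform $\Psi$ linearly to $\Psi+i\mathbf{c}(\mu_\fs)$. The two terms anticommute, so the well only shrinks. The new potential vanishes transversally on $Y$.

Put $N_Y=\fu^*\oplus\fs^*$. The normal bundle of $Y$ in $\mathcal{X}$ is $J$-equivariantly isomorphic to $Y\times N_Y$, because $\fu^*$ has a $B$-stable filtration on whose quotients $U$ acts trivially. Along $Y$, the bundle $\mathcal{E}\otimes\Sigma_\fs$ is a spin module for $TY\oplus N_Y\oplus N_Y^*$. Hence it equals $\mathcal{S}\otimes\bigwedge N_Y$, where $\mathcal{S}$ is an equivariant $\mathrm{Spin}^c$ spinor bundle on $Y$ with determinant line $\cL$. Put $\mathcal{S}_t=\mathcal{S}\otimes\cL^{(t-1)/2}$.

Choose $c_5>c$ with $c_5^2$ larger than every critical value of $|\mu|^2$ on $Y$. Let $Y_0=\{|\mu|\le c_5\}$, and let $\widehat Y_0$ be its completion by a half cylinder. In a thin tube around $Y_0$, deform the metrics and connections to products, and deform the potential to its linearization. The family then agrees near its well with the product family on $\widehat Y_0\times N_Y$. The first factor of this product is the Dirac operator $D^Y_t$ of $\mathcal{S}_t$. The second is $d+d^*+t(x\wedge{}+\iota_x)$ on $N_Y$, whose kernel is an invariant Gaussian. The product family is coercive at infinity. By Lemma \ref{local}, the coefficient of $\tau$ in $\pm E_t$ is its multiplicity in the index of $D_t^Y$.

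Let $\kappa$ be the vector field on $Y$ whose value at $y$ is the tangent vector generated by $\mu(y)\in\fj^*\cong\fj$. Its zeros are the critical points of $|\mu|^2$, so they lie in the interior of $Y_0$. Let $Q_t$ be the index of the transversally elliptic symbol $\mathbf{c}(\xi-\kappa)$ on $\mathcal{S}_t$. It is a formal character of $J$ that does not depend on $c$.

Extend $\kappa$ and $\mu$ to be constant along the cylinder. For $r\ge0$, the computation of Tian and Zhang \cite{TZ} gives
$$\big(D_t^Y-ir\mathbf{c}(\kappa)\big)^2=(D^Y_t)^2+r^2|\kappa|^2+2r\big(t|\mu|^2+i\langle\mu,\mathsf{L}\rangle+O(1)\big).$$
On $\tau$-isotypic sections over the cylinder, the last bracket is at least $c_5(c_5-c)t-O(1)$. So for large $t$ the cylinder is coercive for all $r\geq 0$, and the index does not depend on $r$. For large $r$ it is the multiplicity of $\tau$ in $Q_t$. This is the comparison of Braverman \cite{Br} and Ma and Zhang \cite{MZ} between the transversal index and the index of the deformed operator. In \cite{MZ} it is stated with Atiyah--Patodi--Singer boundary conditions, which give the $L^2$ index on $\widehat Y_0$ when the boundary operator is invertible.

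We have proved that there is a sign $\varepsilon$, independent of $t$ and $c$, with the following property. For every $c>0$ and all sufficiently large odd $t$,
\begin{equation}\label{larget}
E_t-\varepsilon Q_t\ \text{ has no term }\tau\text{ with }|\tau|\le ct.
\end{equation}

\begin{proposition}\label{index}
We have $E_1=\varepsilon Q_1$.
\end{proposition}

\begin{proof}
We first check that the $Q_t$ satisfy the recurrence of Corollary \ref{translate}. A character $\beta$ of $T$ defines a line bundle $\cL_\beta$ on $T\backslash G/Z$. Deforming the character of $Z$ to the trivial one shows that $\cL\cong\cL_{2\lambda}$, equivariantly for $J$. Let $F$ be an algebraic representation of $G$. The substitution $\phi(g)\mapsto g^{-1}\phi(g)$ identifies the sum of the $\cL_\beta$ over the weights of $F$ with the bundle associated to $F|_Z$. Since $Z$ is unipotent, this bundle is $J$-equivariantly isomorphic to $\mathcal{X}\times F$. Hence $\cL$ is a root of \eqref{poly} in $K_J(Y_0)$. The transversal index is linear over the representation ring of $J$, so $\sum F_l|_J\cdot Q_{t+2l}=0$.

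Thus $\Theta_t=E_t-\varepsilon Q_t$ satisfies
$$\Theta_t=-\sum_{l=1}^N(F_0^{-1}F_l)|_J\cdot\Theta_{t+2l}.$$
Let $c_0$ bound the norms of the weights of these coefficients. Given $t_0$, we apply the recurrence at most $t_0$ times to write
$$\Theta_1=\sum_{t_0\le t\le t_0+2N}G_t\cdot\Theta_t,$$
where each $G_t$ is a virtual representation of $J$ with weights of norm at most $c_0t_0$. The coefficient of a fixed $\tau$ in $\Theta_1$ then involves only coefficients of $\Theta_t$ at types $\tau'$ with $|\tau'|\le|\tau|+c_0t_0+O(1)$. For large $t_0$ these all vanish, by \eqref{larget} with $c=c_0+1$.
\end{proof}

Let $\nu\in\ft_R^*$ be the parameter of a discrete series $\delta_\nu$ occurring in a genuine representation of $\widetilde R$. Let $\tau_\nu$ be the representation of $J$ with infinitesimal character $\nu$. Then $\delta_\nu|_J\cdot(\Sigma_\fs^+-\Sigma_\fs^-)=\pm\tau_\nu$, and distinct discrete series give distinct $\tau_\nu$ \cite{AS}. Proposition \ref{index} gives
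$$[W_\lambda:\delta_\nu]=\big|[Q_1:\tau_\nu]\big|.$$

We now apply the $\mathrm{Spin}^c$ form of ``quantization commutes with reduction'', proved in \cite{PV} for compact manifolds and by Hochs and Song \cite{HS} for proper moment maps. Suppose that a compact connected group acts with abelian stabilizers on an even dimensional $\mathrm{Spin}^c$ manifold, and that the determinant line has a proper moment map $2\mu$. The theorem says that the multiplicity of $\tau_\nu$ in the index is the index $Q$ of the reduced space at $\nu$.

To define $Q$ in our case, treat each component of $Y$ separately. Take a generic $\nu'$ near $\nu$ in the affine hull of the moment image in the Weyl chamber of $\nu$. Then $Q$ is the index of the Dirac operator on the compact orbifold $\mu^{-1}(\nu')/T_R$, for the spinor bundle induced by $\mathcal{S}\otimes e^{-i\nu}$. It is zero if $\nu$ is not in the image. The orientation agrees with the symplectic one up to a sign depending only on $C$ and $\nu$.

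For $f=f_0+\nu$, we have $\mu^{-1}(\nu)=q^{-1}(f)$ and $T_R=H(f)_0$. With \eqref{weighted}, this proves the formula of Theorem \ref{mult} when $M$ is non-empty. When $M$ is empty, both sides vanish by Proposition \ref{key}. If $m(\sigma)\ne0$, the formula shows that $q^{-1}(f)$ is non-empty, and $f$ is strongly regular because $\nu$ is regular. This completes the proof of Theorem \ref{mult}.

Finally, suppose $H\cdot f$ is open. Its stabilizer is finite, so by the proof of Lemma \ref{strata} we may take $f=f_0$ for a terminal stage with $R$ finite. Then $J$ is trivial, $q^{-1}(f)=M$, and the sum in Corollary \ref{volume} is $\dim W_\lambda$. By Proposition \ref{key} it is finite exactly when $M$ is compact. In that case Proposition \ref{index} and the Atiyah--Singer theorem give
$$\dim W_\lambda=\Big|\int_Me^{\Omega/2\pi}\widehat A(M)\Big|,$$
where $\Omega$ is the Kostant--Kirillov form. The normal bundles of $M$ in $\cO_\lambda$ and of $\cO_\lambda$ in $\fg^*$ are trivial, so $\widehat A(M)=1$. The integral is thus the Liouville volume of $M$, which proves Corollary \ref{volume}.

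\section{Two Examples}

\begin{example}\label{slodowy}
Let $\{X,X_0,X_-\}$ be an $\mathfrak{sl}_2$-triple whose grading is $\fg=\fg_{-2}\oplus\fg_0\oplus\fg_2$, with $X\in\fg_2$. Let $H$ be the parabolic subgroup with Lie algebra $\fg_0\oplus\fg_{-2}$, and identify $\fg$ with $\fg^*$. The restriction of $X$ to $\fg_{-2}$ has an open orbit, and it defines a terminal stage in which $R$ is the centralizer of the triple. If $\fc$ is the orthogonal complement of $\fr$ in $\fg_0$, then
$$S=X+\fr+\fg_{-2}=X+Z_\fg(X_-).$$
This is the Slodowy slice. By \cite{H}, $\cO_\pi\cap S$ is compact and non-empty exactly when the orbit of $X$ occurs in the wave front cycle of $\pi$. Our condition at this stage is the weaker one that $\cO_\pi\cap S\to\fj^*$ be proper. For the Siegel parabolic subgroup of $\mathrm{Sp}(2n,\mathbb{R})$ there are $n+1$ terminal stages, all of this form, with $R=\mathrm{O}(p,n-p)$. The restriction of $\pi$ is admissible exactly when all $n+1$ of these maps are proper.
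\end{example}

\begin{example}
Let $G$ be simple and noncompact, with Iwasawa decomposition $KAN$, and let $H\subset AN$ be an algebraic subgroup. The restriction of discrete series to $AN$ was studied in \cite{RV} and \cite{RoV}. We claim that $\pi|_H$ is admissible if and only if $H=AN$ and $\pi$ is holomorphic or antiholomorphic. Sufficiency is in \cite{RV}.

Suppose $\pi|_H$ is admissible, and let $f\in q(\cO_\pi)$ be strongly regular. By Theorem \ref{main}, $q^{-1}(f)$ is compact. So $H(f)$ is compact, hence trivial, and $H\cdot f$ is open. The set $H\cdot q^{-1}(f)$ is open, and it is closed because the action is proper. It is therefore all of $\cO_\pi$. Thus $H$ is cocompact in $G$, which forces $H=AN$.

A vector $X$ in the highest restricted root space spans an ideal of $\fh$, so no form in an open orbit vanishes on $X$. Hence $\cO_\pi$ lies in a half space, and it generates a proper invariant convex cone. By \cite{Vi}, $G$ is of Hermitian type and $\lambda$ has the same sign on all roots of $\fp^+$. This says that $\pi$ is holomorphic or antiholomorphic.
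\end{example}

\end{document}
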